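\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conditions}[theorem]{Conditions}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\g{\mathfrak g}\def\z{\mathfrak z}\def\vv{\mathfrak v}\def\uu{\mathfrak u}
\def\A{\mathcal A}\def\K{\mathcal K}\def\HH{\mathcal H}\def\I{\mathcal I}
\def\E{\mathcal E}\def\LL{\mathcal L}\def\RR{\mathcal R}\def\NN{\mathcal N}
\def\ep{\varepsilon}\def\va{\varphi}\def\wh{\widehat}\def\wt{\widetilde}\def\ot{\otimes}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The classification of the $C^*$-algebras of two-step nilpotent Lie groups}
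\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $C^*$-algebras of all simply connected two-step nilpotent Lie groups are classified by geometric data on their spectra. A homeomorphism of the spectra comes from an isomorphism if and only if it respects the Liouville volume on the limit sets of coadjoint orbits and an orientation in $K$-theory. In particular, a diffeomorphism of the duals of the Lie algebras which preserves the orbits and their volume forms lifts to the $C^*$-algebras, whether or not it preserves the symplectic forms.
\end{abstract}

\section{Introduction}

This article determines when two connected, simply connected two-step nilpotent Lie groups $G$ and $G'$ have isomorphic $C^*$-algebras. The Fourier transform $a\mapsto(\pi(a))_\pi$ presents $C^*(G)$ as an algebra of operator fields over the spectrum $\wh G$, which is the space $\g^*/G$ of coadjoint orbits. An isomorphism therefore consists of a homeomorphism $h:\wh G\to\wh{G'}$ and of unitaries between the representation spaces which match the fields. The difficulty lies at the points where the dimension of the orbits drops.

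The behaviour of the fields at these points has been described for the Heisenberg and thread-like groups in \cite{LT}, and in terms of norm controlled dual limits for the groups of dimension at most five in \cite{RL}, for the two-step groups by G\"unther and Ludwig \cite{GL}, and for all nilpotent Lie groups in \cite{BBL}. These descriptions involve maps built from the given group and do not decide whether two of the algebras are isomorphic. The isomorphism problem is stated in \cite{LiL} and \cite{BB}. In \cite{BB}, I.~and D.~Belti\c t\u a show that the Heisenberg groups, the groups of dimension at most five, the thread-like groups and the free two-step group on three generators are determined by their $C^*$-algebras. In \cite[Problem 6.1]{BB2} they ask whether the $C^*$-algebra contains more information than the topological space $\wh G$.

Here the additional information will be identified for all two-step groups. Let $\Gamma_d$ be the set of orbits of dimension $2d$. These orbits are affine subspaces of $\g^*$, and the set $T_d$ of their limits parametrizes the limit sets of sequences in $\Gamma_d$. The limit set belonging to $L\in T_d$ carries a measure $m_L$, obtained by rescaling the Liouville measures of the approaching orbits. Every homeomorphism $h:\wh G\to\wh{G'}$ induces homeomorphisms $T_d\to T_d'$. Moreover, an orbit can be translated into the space of characters, where $h$ acts on its points. Comparing Thom classes there gives an element $c_d(h)\in K^0(\Gamma_d)$ of rank $\pm1$. The precise definitions are given in Section \ref{orbit}; they involve no operators.

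\begin{conditions}\label{cond}~
\begin{enumerate}
\item Volume: for every $d\ge1$ there is a continuous function $j:T_d\to(0,\infty)$ such that
$$h_*m_L=j(L)\,m_{h(L)}\qquad\forall\,L\in T_d.$$
\item Orientation: for every $d\geq1$, the element $c_d(h)$ is the class of a line bundle.
\end{enumerate}
\end{conditions}

It will be proved that \emph{$h$ is induced by an isomorphism $C^*(G)\to C^*(G')$ if and only if it fulfills these two conditions}, and that they also characterize the homeomorphisms induced by Morita equivalences (Theorem \ref{main}). Nothing is assumed about the number of layers $\Gamma_d$ or their singularities. Up to a torsion class, Condition 2 only says that ordinary orientations are preserved (Proposition \ref{ori}). In Section \ref{ex} the invariant is computed for the groups with two-dimensional commutator subgroup and non-zero Pfaffian, where it becomes a finite cyclic word.

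Most of the work goes into the sufficiency of the conditions. The isomorphism is built one layer at a time, and a contraction to the characters shows that the choices made on the lower layers never obstruct the next one. Each step is a uniqueness theorem for extensions. Its proof adapts the strategy of Schafhauser \cite{Sc} and of \cite{CGSTW}: two maps are first made equal modulo operators of relatively small rank, and the remaining difference is removed by $KK$-theory. For the earlier use of $K$-theory as an obstruction for almost multiplicative maps, see \cite{GoL}.

\section{Preliminaries}

\subsection{Two-step nilpotent Lie groups}

All groups are connected and simply connected, and objects belonging to $G'$ carry a prime. Fix a scalar product on $\g$ and write $\g=\vv\oplus\z$ with $\z=[\g,\g]$ and $\vv=\z^\perp$. Identify $\g^*$ with $\vv\times\z^*$. For $\lambda\in\z^*$, let $\omega_\lambda=\lambda([\cdot,\cdot])$, a skew form on $\vv$, and put
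$$W_\lambda=(\ker\omega_\lambda)^\perp,\qquad \Pf(\omega_\lambda)=\big|\det(\omega_\lambda|_{W_\lambda})\big|^{1/2},\qquad \Pf(0)=1 .$$

The compact operators on a separable infinite-dimensional Hilbert space are denoted by $\K$. For a second countable locally compact Hausdorff space $T$, $KK_T$ is Kasparov's $C_0(T)$-linear theory and $K^0(T)=KK_T(C_0(T),C_0(T))$ is representable $K$-theory \cite[\S2]{Ka}. Thus $K^0(T)$ is the set of homotopy classes of maps from $T$ to the Fredholm operators. A class which vanishes on a closed subset vanishes on a neighbourhood of it.

\subsection{Orbit method}\label{orbit}

The Kirillov map identifies $\wh G$ with $\g^*/G$ as a topological space \cite{Br}. The orbit of $(\xi,\lambda)$ is $(\xi+W_\lambda)\times\{\lambda\}$, and its Liouville measure is $\Pf(\omega_\lambda)^{-1}$ times the Euclidean measure. The sets $S_d=\Gamma_0\cup\dots\cup\Gamma_d$ are closed, and $\Gamma_0=\vv$ is the set of characters.

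Let $T_d$ be the closure of $\Gamma_d$ in the manifold of $2d$-dimensional affine subspaces of $\g^*$. Its elements will be called \emph{flats}. They have the form
$$L=(\xi+W_L)\times\{\lambda\},\qquad W_\lambda\subset W_L\subset\vv,\quad \xi\perp W_L .$$
If $\omega_\lambda$ has rank $2e$, then $L/G\subset\Gamma_e$ is a Euclidean space of dimension $2(d-e)$. Let $m_L$ be $\Pf(\omega_\lambda)$ times its Euclidean measure. Integrating the Liouville measures against $m_L$ gives the Euclidean measure of $L$. For an orbit $O$ one has $m_O=\Pf(\omega_\lambda)\delta_O$.

\begin{lemma}\label{flats}
A homeomorphism $h:\wh G\to\wh{G'}$ maps $\Gamma_d$ onto $\Gamma'_d$ and induces a homeomorphism $L\mapsto h(L)$ of $T_d$ onto $T'_d$.
\end{lemma}

\begin{proof}
Consider Kuratowski convergence of closed sets. As the map $\g^*\to\wh G$ is continuous and open, it does not matter whether invariant sets are regarded in $\g^*$ or in $\wh G$. For affine subspaces of fixed dimension with a non-empty limit, this is the usual convergence. So the sets $L/G$ are exactly the non-empty Kuratowski limits of sequences of points of $\wh G$, and $h$ respects them and their convergence.

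Let $2n$ be the maximal orbit dimension. Since $\Gamma_n$ is dense, every $O\in\Gamma_e$ lies in a flat of $T_n$. Hence the largest dimension of a set $L/G$ containing $O$ is $2(n-e)$. This determines first $n$ and then $e$ topologically.
\end{proof}

Fix $h$ and $d\ge1$. The spaces $W_L$ and $W'_{h(L)}$ form Euclidean vector bundles $W$ and $W'$ over $T_d$. Let $\wt T_d$ be the space of triples $(L,J,J')$, where $J$ and $J'$ are orthogonal complex structures on $W_L$ and $W'_{h(L)}$. It is a bundle over $T_d$ with compact fibres. Let $\wt T_{d,e}$ be the closed subset on which $L/G\subset S_e$. Over $\Gamma_d$ both skew forms are non-degenerate, and their polar decompositions give complex structures, called \emph{polar}. They embed $\Gamma_d$ into $\wt T_d$. (Their common sign is fixed in Lemma \ref{bott}. Reversing it multiplies $c_d(h)$ by a line bundle.)

For $t\in[0,1]$ put $L_t=(\xi+W_L)\times\{t\lambda\}$. This is again in $T_d$, and $W_{L_t}=W_L$. Choose isometries $W'_{h(L)}\to W'_{h(L_t)}$ which are continuous in $(L,t)$ and equal to the identity for $t=1$; this choice is unique up to homotopy. Transporting $J$ and $J'$ one obtains a homotopy
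\begin{equation}\label{contr}
R_t:\wt T_d\to\wt T_d,\qquad R_1=\mathrm{id},\qquad R_0(\wt T_d)\subset\wt T_{d,0},\qquad R_t(\wt T_{d,e})\subset\wt T_{d,e}.
\end{equation}

\begin{definition}
Over $\wt T_{d,0}$ the flats consist of characters, so the maps $h:L\to h(L)$ form a fibre preserving homeomorphism between the complex bundles $W$ and $W'$. It carries the $K$-theoretic Thom class of $W$, taken with fibrewise compact supports, to $c^0$ times that of $W'$, where $c^0\in K^0(\wt T_{d,0})$. Put
$$\wt c=R_0^*c^0\in K^0(\wt T_d)\qquad\text{and}\qquad c_d(h)=\wt c\,|_{\Gamma_d}.$$
The homeomorphism $h$ is called \emph{oriented} if all the $c_d(h)$ have rank $+1$ everywhere.
\end{definition}

\subsection{Fields of twisted group algebras}\label{fields}

Let $T$ be a second countable locally compact Hausdorff space of finite dimension. Let $W\to T$ be a Euclidean bundle of rank $2d\geq2$ with a continuous field $\omega$ of skew forms. The twisted group algebra $\A_t=C^*(W_t,\omega_t)$ is generated by the integrals $\int f(w)\delta_w\,dw$, where $\delta_w\delta_{w'}=e^{-\pi i\omega_t(w,w')}\delta_{w+w'}$. The functions in $C_c(W)$ define a continuous field \cite{Ri}, whose algebra $\A$ of sections vanishing at infinity is separable and nuclear.

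One has $\A_t\cong C_0(\ker\omega_t)\ot\K_t$, where $\K_t=\C$ if $\omega_t=0$ and $\K_t=\K$ otherwise. The canonical trace $\tau_t(f)=f(0)$ is $\Pf(\omega_t)$ times the product of the Lebesgue integral and $\Tr$. Put
$$\hbar(t)=|\det\omega_t|^{1/2},\qquad Y=\{\hbar>0\},\qquad\Sigma=T\setminus Y.$$
The Fock representations identify $\A|_Y$ with $C_0(Y,\K(\HH))$ for a Hilbert bundle $\HH$ with a unit vacuum section, and $\tau_y=\hbar(y)\Tr$ for $y\in Y$.

\begin{lemma}\label{trace}
The elements $a\in\A$ for which $t\mapsto\tau_t(a_t^*a_t)$ is finite and continuous form a self-adjoint ideal containing $C_c(W)$. If $a\ge0$ is in the Pedersen ideal of $\A$ or of $\A\ot\K$, then $t\mapsto\tau_t(a_t)$ is finite and continuous.
\end{lemma}

\begin{proof}
For $a\ge0$, the function $\tau_t(a_t)$ is the supremum of the continuous functions $\langle a_tf_t,f_t\rangle_{L^2}$ with $f\in C_c(W)$ and $\|f\|_\A\le1$. So it is lower semicontinuous. If a sum of two such functions is finite and continuous, then so are both summands. Hence the positive elements with finite continuous trace form a hereditary cone, which is invariant under $a^*a\mapsto aa^*$. Its span is an ideal. This ideal contains $f^**f$ for $f\in C_c(W)$, so it is dense and contains the Pedersen ideal. The same proof applies to $\A\ot\K$.
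\end{proof}

The next lemma is a version with parameters of a known construction for the Heisenberg group (see \cite{ENN}).

\begin{lemma}\label{bott}
An orthogonal complex structure $J$ on $W$ determines an invertible class $b\in KK_T(C_0(T),\A)$, compatible with restriction, with the following properties.
\begin{enumerate}
\item $b=[P]-[P_\infty]$ for projections $P,P_\infty$, where $P_\infty\in M_N(C_b(T))$ is nowhere $0$ or $1$, and $P-P_\infty$ is a bounded continuous section of $M_N(\A)$.
\item Where $\omega=0$, the class $b$ is the Thom class of $(W,J)$.
\item If $J$ is polar over $Y$, then the pair $(P,P_\infty)$ has index $1\in K^0(Y)$ in the Fock representations.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the exterior algebra of $(W,J)$, with grading $\gamma$ and Clifford multiplication $\mathrm{cl}$, and let $x(w)$ be the self-adjoint generator of $u\mapsto\delta_{uw}$. For an orthonormal basis $(w_i)$ of $W_t$, put $Q_t=\sum x(w_i)\ot \mathrm{cl}(w_i)$. Then $Q_t^2$ is the sum of $\sum x(w_i)^2$ and an endomorphism of $\Lambda_t$ which is linear in $\omega_t$. By Mehler's formula, $e^{-uQ_t^2}$ and $Q_te^{-uQ_t^2}$ are given for $u>0$ by integrable functions on $W_t$ depending continuously on $t$. So $g(Q)$ is a continuous section for every $g\in C_0(\R)$.

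Let $P_\infty$ be the projection onto $\Lambda^{\rm odd}$ and let $P=P_\infty+(\gamma+Q)(1+Q^2)^{-1}$ be the graph projection of the part of $Q$ from even to odd forms. Embedding $\Lambda$ into a trivial bundle gives 1. For $\omega=0$, the Fourier transform turns $Q$ into Clifford multiplication, which gives 2. For polar $J$, the operator $Q^2$ is a supersymmetric harmonic oscillator. Its kernel is the vacuum tensored with $\Lambda^0$ or with $\Lambda^d$, according to the sign of $J$. The sign is chosen to give $\Lambda^0$, and 3 follows.

For fixed $t$, a change of $J$ changes $b_t$ at most by a sign. Splitting $W_t$ into orthogonal planes adapted to $\omega_t$ then shows that $\pm b_t$ is a product of Bott classes and of classes of rank one projections. So every $b_t$ is invertible. By \cite[Theorem 1.1]{Da}, a fibrewise invertible class between separable nuclear continuous fields over a finite-dimensional compact metrizable space is invertible. Apply this to the one-point compactification of $T$, with fibre $0$ at infinity.
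\end{proof}

\subsection{The fields attached to $G$}\label{Gfields}

Let $L=(\xi+W_L)\times\{\lambda\}$, $\ell=(\xi,\lambda)$ and $\uu=(\vv\ominus W_L)\oplus\z$. The quotient of $C^*(G)$ with spectrum $L/G$ is the algebra $C^*(G/U,\chi_\ell)$ of \cite[Section 2.4]{GL}, which is $C^*(W_L,\omega_\lambda)$. The quotient map is
$$f\mapsto f_L,\qquad f_L(w)=\int_\uu f(w+u)e^{-2\pi i\langle\ell,u\rangle}\,du .$$
For $f\in C_c^\infty(G)$, the function $f_L$ is continuous in $L$ and tends to $0$ in the $L^1$-norm as $L\to\infty$. So for every space $T$ with a proper map to $T_d$ one gets a field $\A$ and a homomorphism $C^*(G)\to\A$ which is onto in each fibre. Moreover,
\begin{equation}\label{tauL}
\tau_L(a_L)=\int_{L/G}\Tr\pi(a)\,dm_L(\pi)\qquad\forall\,a\ge0 .
\end{equation}
The quotient of $C^*(G)$ with spectrum $S_e$ will be denoted by $A_e$.

\section{Necessity of Conditions 1 and 2}

The following proposition says that the action of an isomorphism on the classes $b$ depends only on $h$. It is used in both directions of the main result.

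\begin{proposition}\label{class}
Let $\alpha:A_e\ot\K\to A'_e\ot\K$ be an isomorphism inducing $h|_{S_e}$. Then $\alpha$ induces an isomorphism of the stabilized fields over $\wt T_{d,e}$, and $\alpha_*b=\wt c\cdot b'$ over this set.
\end{proposition}

\begin{proof}
The map $\alpha$ induces isomorphisms of the quotients belonging to $L$ and $h(L)$. They preserve the sections coming from $A_e\ot\K$, so they form an isomorphism of fields. By Lemma \ref{bott}, $\alpha_*b=\kappa\cdot b'$ for a unique $\kappa\in K^0(\wt T_{d,e})$. On the characters, $\alpha$ is the composition with $h^{-1}$, followed by a $C_0(\vv')$-linear automorphism of $C_0(\vv',\K)$. The latter is implemented by a unitary multiplier, since $H^2(\vv',\Z)=0$. Hence $\kappa=c^0$ on $\wt T_{d,0}$, and (\ref{contr}) gives $\kappa=R_0^*\kappa=R_0^*c^0$.
\end{proof}

\begin{proposition}\label{nec}
A homeomorphism induced by a Morita equivalence fulfills Conditions \ref{cond}.
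\end{proposition}

\begin{proof}
By \cite{BGR}, $h$ is induced by an isomorphism $\alpha$ of the stabilized algebras. Over $\Gamma_d$, the class $b$ is represented by the field of vacuum projections. Its image under $\alpha$ is a continuous field of rank one projections, that is, a line bundle. By Proposition \ref{class} with $e=d$, the class of this bundle is $c_d(h)$.

Let $a\geq0$ be in the Pedersen ideal of $C^*(G)\ot\K$. By Lemma \ref{trace}, the functions $\tau_L(a)$ and $\tau'_{h(L)}(\alpha(a))$ are continuous on $T_d$. On the dense set $\Gamma_d$, the first is $j=\hbar/\hbar'$ times the second. Given $L$, one can choose $a$ so that both are positive at $L$. So $j$ extends to a continuous positive function on $T_d$, and $\tau_L=j(L)\tau'_{h(L)}\circ\alpha$. By (\ref{tauL}), this is Condition 1.
\end{proof}

\section{Sufficiency of Conditions 1 and 2}

\subsection{The setting}

Let $\A$ and $\A'$ be fields as in Section \ref{fields} with the same $T$, $d$ and $Y$, and with complex structures which are polar over $Y$. Assume that $Y$ is homeomorphic to a locally finite simplicial complex of dimension $k$. The passage from one layer to the next rests on the following theorem, whose proof occupies Sections \ref{defs}--\ref{third}.

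\begin{theorem}\label{ext}
Let $\beta:\A|_\Sigma\to\A'|_\Sigma$ be a $C_0(\Sigma)$-linear isomorphism such that
\begin{enumerate}
\item[(i)] $\hbar/\hbar'$ extends to a continuous function $j:T\to(0,\infty)$, and $\tau_s=j(s)\tau'_s\circ\beta_s$ for all $s\in\Sigma$;
\item[(ii)] $\beta_*b=c\cdot b'$ over $\Sigma$, for some $c\in K^0(T)$ whose restriction to $Y$ is the class of a line bundle $\LL$.
\end{enumerate}
Then $\beta$ extends to a $C_0(T)$-linear isomorphism $\A\to\A'$.
\end{theorem}

\subsection{Definitions}\label{defs}

Put $D=\A|_\Sigma$. Sections $a\in\A$ and $a'\in\A'$ are said to \emph{match} if $\beta(a|_\Sigma)=a'|_\Sigma$. Over $Y$, represent $\A$ on $\HH\ot\LL$ and $\A'$ on $\HH'$. By the theorem of Dixmier and Douady \cite[10.8.7]{Di}, both bundles can be identified with $Y\times H$ for a Hilbert space $H$. Let $M$ be the algebra of bounded $*$-strongly continuous maps $Y\to B(H)$. For matching sections, let $\va(a|_\Sigma)$ and $\psi(a|_\Sigma)$ be the classes of $a|_Y$ and $a'|_Y$ in $M/C_0(Y,\K)$. These are the Busby maps of the two extensions. It thus suffices to find a unitary in $M$ which conjugates $\va$ into $\psi$.

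For an operator $x$ and $y\in Y$ define
$$|x|_y=\inf\{\ep>0:\ \|x-z\|\le\ep\text{ for some }z\text{ with }\hbar(y)\rk z\le\ep\}.$$
This quantity is subadditive, $*$-invariant, at most $\|x\|$ and continuous in $(x,y)$. It does not increase when $x$ is multiplied by contractions. Let $\I$ consist of the bounded norm continuous maps $x:Y\to\K$ such that $\|x(y)\|\to0$ as $y\to\infty$ in $T$, and $|x(y)|_y\to0$ as $y$ tends to any point of $\Sigma$. This is a closed ideal of $M$, and
$$I=\I/C_0(Y,\K)$$
is a $C_0(\Sigma)$-algebra. Note that a sequence tending to infinity in $Y$ has a subsequence which tends either to infinity in $T$ or to a point of $\Sigma$.

Finally, let $\mathbf n_y$ be the number operator on the Fock space $\HH_y$ and put
$$Z_y=\exp(i\vartheta(y)\mathbf n_y),\qquad\vartheta=\hbar^{1/(2d)}.$$
Define $Z'$ in the same way for $\A'$. Both are unitaries in $M$.

\subsection{Sequences converging to $\Sigma$}\label{seq}

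Fix a sequence $y_n\to s\in\Sigma$ in $Y$ and a free ultrafilter. Limits and the words ``most $n$'' refer to this ultrafilter. Let $\RR$ be the norm ultrapower of $B(H)$, and put $|x|=\lim|x_n|_{y_n}$ for $x=(x_n)\in\RR$. The elements having a representative with $\hbar(y_n)\rk x_n$ bounded form an algebraic ideal $\NN$. Using such representatives, $\sigma(x)=\lim\hbar(y_n)\Tr x_n$ is a well defined positive trace on $\NN$. Chebyshev's inequality gives
\begin{equation}\label{cheb}
|x|\le\sigma(x)^{1/2}\qquad\text{for }0\le x\in\NN .
\end{equation}
Write $D_s\ot C(\T)=C_0(X)\ot\K_s$, where $X=\R^m\times\T$ and $m\geq1$. Let $e_{ll'}$ be matrix units of $\K_s$, and let $1_r$ be the unit of $M_r\subset\K_s$. If $\K_s=\C$, then always $r=1$.

\begin{lemma}\label{distr}
For matching sections $a,a'$ and $\gamma\in C(\T)$, the formulas
$$\Phi(a_s\ot\gamma)=\big(a(y_n)\gamma(Z_{y_n})\big),\qquad\Psi(a_s\ot\gamma)=\big(a'(y_n)\gamma(Z'_{y_n})\big)$$
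define homomorphisms $C_0(X)\ot\K_s\to\RR$. There is a Haar measure $\mu$ on $X$ such that, for $g\in C_c(X)$, both $\Phi(g\ot e_{11})$ and $\Psi(g\ot e_{11})$ lie in $\NN$ and have trace $\int g\,d\mu$.
\end{lemma}

\begin{proof}
Conjugation by $Z_y$ rotates $W_y$ through the angle $\vartheta(y)$, and $\vartheta(y_n)\to0$. So $\|[Z_{y_n},a(y_n)]\|\to0$, first for $a\in C_c(W)$ and then for all $a$. Hence $\Phi$ is a homomorphism.

For $|\zeta|<1$, Mehler's formula reads
$$\Tr(\zeta^{\mathbf n}\delta_w)=(1-\zeta)^{-d}\exp\Big(-\frac{1+\zeta}{1-\zeta}\,q(w)\Big)$$
with a positive quadratic form $q$. Its modulus is at most $|1-\zeta|^{-d}$. Let $\zeta$ tend to $e^{il\vartheta}$, where $0\ne l\in\Z$. For $f\in C_c(W)$ this gives, along the sequence,
$$\hbar\,|\Tr(f^*Z^lf)|\le\hbar\,|1-e^{il\vartheta}|^{-d}\,\|f*f^*\|_1=O(\hbar^{1/2}).$$
Let $x$ be in the ideal of Lemma \ref{trace}. One can choose $f$ so that $\tau_t((x-f)^*(x-f))$ is small at $t=s$, and hence near $s$. By the Cauchy--Schwarz inequality it follows that
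\begin{equation}\label{equi}
\hbar(y_n)\Tr\big(x(y_n)^*\gamma(Z_{y_n})x(y_n)\big)\longrightarrow\tau_s(x_s^*x_s)\int_\T\gamma\qquad\forall\,\gamma\in C(\T).
\end{equation}
If $0\le g_0\in C_c(\R^m)$, then $g_0\ot e_{11}$ lifts to an element $x=(a-1)_+$ with $0\le a\in\A$. Lemma \ref{trace}, applied to $(a-\frac12)_+$, shows that $\hbar(y_n)\rk x(y_n)$ is bounded. As $\NN$ is an ideal, it contains $\Phi(g\ot e_{11})$ for all $g\in C_c(X)$. The traces of these elements define a Radon measure, and by (\ref{equi}) it is the product of the measure defining $\tau_s$ and the normalized measure on $\T$. By (i), the same argument for $\Psi$ gives the same measure.
\end{proof}

The following construction is used twice. Let $O_i\subset X$ be finitely many disjoint open sets, and let $C_i\subset O_i$ be compact. Choose $g_i,\tilde g_i\in C_c(O_i)$ with values in $[0,1]$, $\tilde g_i=1$ on $C_i$ and $g_i\tilde g_i=\tilde g_i$. Take a positive representative of $x=\Phi(\tilde g_i\ot e_{11})$, and let $q_i$ be the class of its spectral projections for $[\frac12,\infty)$. Then $(2x-1)_+\le q_i\le2x$, so
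$$q_i\in\NN,\qquad\sigma(q_i)\ge\mu(C_i),\qquad\Phi(g_i\ot e_{11})q_i=q_i.$$
The elements $v_{il}=\Phi(g_i\ot e_{l1})q_i$, $l\le r$, satisfy
\begin{equation}\label{vil}
v_{il}^*v_{i'l'}=\delta_{ii'}\delta_{ll'}q_i,\qquad\Phi(a)v_{il}=\sum_{l'}(a_i)_{l'l}\,v_{il'}
\end{equation}
whenever $a\in C_0(X)\ot M_r$ has the constant value $a_i$ on $\supp g_i$. These relations persist if $q_i$ is replaced by a subprojection.

\begin{lemma}\label{local}
For a finite set $\mathcal G$ of contractions in $C_0(X)\ot\K_s$ and $\ep>0$, there is a unitary $u\in\RR$ with $|u\Phi(a)-\Psi(a)u|\le4\ep$ for all $a\in\mathcal G$.
\end{lemma}

\begin{proof}
As $\ep$ is arbitrary, one may assume that the elements of $\mathcal G$ take values in $M_r$ and are supported in the product $C$ of a cube and $\T$. Up to a null set, divide $C$ into open cells $O_i$ on which they oscillate by at most $\ep$. Choose the $C_i$, and $g\in C_c(X)$ with $0\le g\le1$ and $g=1$ on $C$, such that $\int g\,d\mu-\sum\mu(C_i)<\ep^2/r$. Construct $q_i$ for $\Phi$ and $q_i'$ for $\Psi$, with the same $g_i$. After shrinking the larger of the two, their representatives have equal ranks, so there is a partial isometry $z_i$ from $q_i$ to $q'_i$.

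Then $v=\sum v'_{il}z_iv_{il}^*$ is a partial isometry. By (\ref{vil}), $\|v\Phi(a)-\Psi(a)v\|\le2\ep$ for $a\in\mathcal G$. The element $x=\Phi(g\ot1_r)-v^*v$ is positive, $\sigma(x)<\ep^2$, and $(1-v^*v)\Phi(a)=x\Phi(a)$. So $|(1-v^*v)\Phi(a)|\le\ep$ by (\ref{cheb}), and likewise $|\Psi(a)(1-vv^*)|\le\ep$. Represent $v$ by partial isometries of finite rank and extend these to unitaries.
\end{proof}

Below, $D_s^+$ is the unitization of $D_s$, and $\Phi_n(a)$ is a representative of $\Phi(a\ot1)$, with $\Phi$ extended unitally.

\begin{lemma}\label{dil}
Let $\rho_n:D_s^+\to B(H_1)$ be completely positive contractions with $|\rho_n(1)|_{y_n}\to0$, and let $E_n\subset H$ be subspaces with $\hbar(y_n)\dim E_n\to0$. Given a finite set $\mathcal G\subset D_s^+$ and $\ep>0$, there is for most $n$ a contraction $v_n:H_1\to E_n^\perp$ such that $\|v_n^*\Phi_n(a)v_n-\rho_n(a)\|<3\ep$ for all $a\in\mathcal G$.
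\end{lemma}

\begin{proof}
Take a fine partition of unity $f_1,\dots,f_p\in C_c(\R^m)$ on a large ball, with $\sum f_i\le1$, distinct points $x_i\in\supp f_i$, and a point $x_0$ far away. Define unital completely positive maps between $D_s^+$ and $\bigoplus_{i=0}^pM_r$ by
$$\chi(a)=(1_ra(x_i)1_r)_i,\qquad\eta((a_i)_i)=\sum_{i\ge1}f_i\ot a_i+(a_0)_{11}\Big(1-\sum_{i\ge1}f_i\ot1_r\Big).$$
For suitable choices and large $r$, one has $\|\eta\chi(a)-a\|<\ep$ on $\mathcal G$. Apply (\ref{vil}) to small neighbourhoods $O_i$ of $\{x_i\}\times\T$, with $\mu(C_i)>0$. For most $n$ this yields isometries
$$V_n:\C^{(p+1)r}\ot\C^{N_n}\to H\quad\text{with}\quad\|V_n^*\Phi_n(a)V_n-\chi(a)\ot1\|<\ep\quad\forall\,a\in\mathcal G,$$
where $\lim\hbar(y_n)N_n>0$.

Compressing $\rho_n$ by spectral projections of $\rho_n(1)$ causes an error tending to $0$ and allows one to assume that $r_n=\rk\rho_n(1)$ satisfies $\hbar(y_n)r_n\to0$. Stinespring's theorem gives contractions $w_n:H_1\to\C^{(p+1)r}\ot\C^{rr_n}$ with $\rho_n\eta(\cdot)=w_n^*(\cdot\ot1)w_n$. The vectors $\zeta\in\C^{N_n}$ with $V_n(\C^{(p+1)r}\ot\zeta)\perp E_n$ form a subspace of codimension at most $(p+1)r\dim E_n$. For most $n$ one can therefore embed $\C^{rr_n}$ into this subspace and put $v_n=V_nw_n$.
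\end{proof}

\subsection{First step: equality modulo $I$}

The unitaries of Lemma \ref{local} will be glued by using each of them on a spectral subspace of $Z$. This is modelled on the contraction of unitary groups by Popa and Takesaki \cite{PT}. In the barycentric subdivision of a triangulation of $Y$, the barycentre of an $i$-simplex is said to have \emph{colour} $i$. The carrier of a point $y$ has at most one vertex of colour $i$. Its barycentric coordinate is denoted by $f_i(y)$, and $f_i(y)=0$ if there is no such vertex.

\begin{proposition}\label{step1}
There is a unitary $U\in M$ such that $UaU^*-a'\in\I$ for all matching sections $a,a'$.
\end{proposition}

\begin{proof}
Choose matching contractions $a_p,a'_p$ such that the $a_p|_\Sigma$ are dense in the unit ball of $D$. For a unitary $u$ on $H$ put
$$\delta(y,u)=\sum_{p\ge1,\ l\in\Z}2^{-p-|l|}\,\big|ua_p(y)Z_y^l-a'_p(y)(Z'_y)^lu\big|_y .$$
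This is continuous in $y$. By Lemma \ref{local}, $\inf_u\delta(y,u)\to0$ as $y\to\infty$ in $Y$. So this infimum is strictly smaller than some $\eta\in C_0(Y)$. Triangulate $Y$ so that the open stars refine the cover by the sets $\{\delta(\cdot,u)<\eta\}$, and subdivide barycentrically. Choosing a unitary for each vertex gives locally constant functions $u_i$ on $\{f_i>0\}$ with $\delta(y,u_i(y))<\eta(y)$. Where $f_i(y)=0$, let $u_i(y)$ be any unitary with this property.

Put $t_i=f_0+\dots+f_{i-1}$. For $t\in[0,1]$ define
$$g_i(y,e^{2\pi it})=\min\Big(1,\ \hbar(y)^{-1}\mathrm{dist}\big(t,\R\setminus(t_i(y),t_{i+1}(y))\big)\Big),$$
and let
$$F(y)=\sum_{i=0}^kg_i(y,Z'_y)\,u_i(y)\,g_i(y,Z_y).$$
The $g_i$ are continuous, pairwise orthogonal and at most $f_i/\hbar$. Hence $F$ is a contraction in $M$. It will be shown that for matching sections
\begin{equation}\label{F}
Fa-a'F,\quad(F^*F-1)a,\quad(FF^*-1)a'\ \in\ \I .
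\end{equation}

Take $y_n\to s$ as in Section \ref{seq}, and write $x\equiv x'$ if $|x-x'|=0$. Denote the classes of $F(y_n)$, $u_i(y_n)$ and $g_i(y_n,Z_{y_n})$ in $\RR$ by $F$, $u_i$ and $G_i$. Then $u_i\Phi(\cdot)\equiv\Psi(\cdot)u_i$. Let $\bar t_i=\lim t_i(y_n)$, and let $\chi:\T\to[0,1]$ be continuous and equal to $1$ near the points $\exp(2\pi i\bar t_i)$. Let $\gamma_i$ be the product of $1-\chi$ and the indicator function of the arc from $\bar t_i$ to $\bar t_{i+1}$. For most $n$ one has $g_i(y_n,\cdot)(1-\chi)=\gamma_i$. So for $x_i=a_s\ot\gamma_i$,
$$G_{i'}\Phi(x_i)=\Phi(x_i)G_{i'}=\delta_{ii'}\Phi(x_i),$$
and similarly for $\Psi$. Consequently
$$F\Phi(x_i)\equiv\Psi(x_i)u_i\equiv\Psi(x_i)F,\qquad F^*F\Phi(x_i)\equiv\Phi(x_i),\qquad FF^*\Psi(x_i)\equiv\Psi(x_i).$$
Now $\sum x_i=a_s\ot(1-\chi)$. By Lemma \ref{distr} and (\ref{cheb}), $|\Phi(a_s\ot\chi)|$ and $|\Psi(a_s\ot\chi)|$ tend to $0$ with $\int\chi$. This proves (\ref{F}).

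By (\ref{F}), the unitary
$$U_1=\begin{pmatrix}F&(1-FF^*)^{1/2}\\(1-F^*F)^{1/2}&-F^*\end{pmatrix}$$
conjugates $a\oplus0$ into $a'\oplus0$ modulo $M_2(\I)$. To remove the zero summands, let $H=L^2(0,\infty)$ and let $a_0\in\A$ be strictly positive. If $v(y)$ is the right shift by a sufficiently large continuous function of $y$, then $a_0v\in C_0(Y,\K)$, and hence $av\in C_0(Y,\K)$ for all $a\in\A$. Fix a unitary $(s_1,s_2):H\oplus H\to H$. Then $V=(1-vv^*+vs_1v^*,\ vs_2)$ is a $*$-strongly continuous field of unitaries $H\oplus H\to H$, and $V(a\oplus0)V^*-a\in C_0(Y,\K)$. Construct $V'$ likewise and put $U=V'U_1V^*$.
\end{proof}

After changing the trivialization of $\HH'$ by $U$, it is assumed from now on that $\va(a)-\psi(a)\in I$ for all $a\in D$.

\subsection{Second step: absorption}

The next statement plays the role of Voiculescu's theorem.

\begin{proposition}\label{step2}
Let $\rho:D^+\to I\ot\K(\ell^2)$ be a completely positive contraction which is $C_0(\Sigma)$-linear on $D$, and let $e\in I$ be a positive contraction. There are $v_1,v_2,\ldots\in I$ such that
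$$ev_p=0\qquad\text{and}\qquad v_p^*\va(a)v_q=\rho(a)_{pq}\qquad\forall\,a\in D^+\ \ \forall\,p,q.$$
\end{proposition}

\begin{proof}
Lift $e$ to a positive contraction in $\I$. By the Choi--Effros theorem, $\rho$ lifts to $\I\ot\K(\ell^2)$, which gives completely positive contractions $\rho_y:D^+\to\K(H\ot\ell^2)$. If $a\in D$ vanishes at $s$, then $\rho_y(a)\to0$ as $y\to s$, by $C_0(\Sigma)$-linearity. So along a sequence $y_n\to s$, the maps $\rho_{y_n}$ are asymptotically equal to maps factoring through $D_s^+$: compose them with a unital completely positive section $D_s^+\to D^+$. Choose a sequence $a_1=1,a_2,\dots$ of self-adjoint contractions in $\A^+$ whose images are dense in the self-adjoint unit ball of $D^+$.

For every $\nu\ge1$ there are $\epsilon_\nu>0$ and a compact set $Y_\nu\subset Y$ with the following property. If $y\notin Y_\nu$ and $\hbar(y)\dim E\le\epsilon_\nu$, then there is a contraction $v:H\ot\ell^2\to E^\perp$ with
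\begin{equation}\label{approx}
\|v^*a_p(y)v-\rho_y(a_p)\|\le1/\nu\qquad\forall\,p\le\nu .
\end{equation}
Indeed, otherwise there would be counterexamples $(y_n,E_n)$ with $y_n\to\infty$ in $Y$ and $\hbar(y_n)\dim E_n\to0$. If a subsequence tends to infinity in $T$, then $v=0$ eventually works. If a subsequence converges in $T$, then Lemma \ref{dil} gives a contradiction.

Multiply $v$ on the right by the spectral projection of $\rho_y(1)$ for $(\nu^{-2},\infty)$. Then (\ref{approx}) holds with $3/\nu$, and the rank of $v$ is at most that of this projection. One may assume that $\epsilon_\nu$ decreases to $0$, that the $Y_\nu$ exhaust $Y$, and that $Y_\nu\subset\mathrm{int}\,Y_{\nu+1}$. By the definition of $\I$, the $Y_\nu$ can be taken so large that for $y\notin Y_\nu$
\begin{equation}\label{ranks}
\hbar(y)\rk v\le2^{-k-4}\epsilon_{\nu+1}/\nu,\qquad\hbar(y)\dim E_\nu(y)\le\epsilon_\nu/2,
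\end{equation}
where $E_\nu(y)$ is the spectral subspace of $e(y)$ for $(1/\nu,\infty)$.

Let $\nu(y)$ be the largest $\nu$ with $y\notin Y_\nu$, and $\nu(y)=0$ on $Y_1$. Triangulate $Y$ so finely that any $y,y'$ in a common simplex satisfy $|\nu(y)-\nu(y')|\le1$ and $\hbar(y)\le2\hbar(y')$, and that the values of $e$, $a_p$ and $\rho(a_p)$ at $y$ and $y'$ differ by at most $1/(\nu(y)+1)$ for $p\le\nu(y)$. Subdivide barycentrically. Each vertex then has at most $2^{k+1}$ neighbours of smaller colour.

Choose operators $v_y$ at the vertices in the order of increasing colour. If $\nu(y)=0$, put $v_y=0$. Otherwise use the above property with $\nu=\nu(y)$, taking for $E$ the span of $E_\nu(y)$ and of the ranges of $a_p(y)v_{y'}$, where $p\le\nu$ and $y'$ is a neighbour of smaller colour. By (\ref{ranks}), $\hbar(y)\dim E\le\epsilon_\nu$, so this is allowed.

Finally put $v(y)=\sum f_i(y)^{1/2}v_{y_i}$, where $y_i$ is the vertex of colour $i$ of the carrier of $y$. This function is bounded and norm continuous. By the choice of $E$, the mixed terms in $v(y)^*a_p(y)v(y)$ tend to $0$ as $y\to\infty$ in $Y$. Therefore
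$$v(y)^*a_p(y)v(y)-\rho_y(a_p)\to0,\qquad e(y)v(y)\to0,\qquad\hbar(y)\rk v(y)\to0 .$$
The case $p=1$ shows that $v$ vanishes at infinity in $T$. So the components of $v$ with respect to the basis of $\ell^2$ lie in $\I$, and their classes are the required elements.
\end{proof}

\subsection{Third step: $K$-theory}\label{third}

The stable uniqueness theorem of Dadarlat and Eilers \cite{DE} will be used in its ideal-related form \cite[Section 13]{Ga} (see also \cite{Sz}). Over the space $\Sigma$ it says the following.

\medskip
\noindent\emph{Let $D$ and $I_0$ be separable $C_0(\Sigma)$-algebras, with $D$ nuclear. Let $\va,\psi$ be $C_0(\Sigma)$-linear homomorphisms from $D$ to the multipliers of $I_0$, with difference in $I_0$ and $[\va,\psi]=0$ in $KK_\Sigma(D,I_0)$. Then there are a $C_0(\Sigma)$-linear representation $\theta$ of $D$ on a countably generated Hilbert $I_0$-module $\E$ and a norm continuous path of unitaries $w_t\in1+\K(I_0\oplus\E)$, $t\geq0$, such that}
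\begin{equation}\label{stable}
\lim_{t\to\infty}w_t(\va\oplus\theta)(a)w_t^*=(\psi\oplus\theta)(a)\qquad\forall\,a\in D.
\end{equation}
One may assume that $w_0=1$. For this, add a zero representation to $\theta$, replace $w_t$ by $w_t\oplus w_0^*$, and connect $w_0\oplus w_0^*$ to $1$.

\begin{proposition}\label{step3}
There is a separable $C^*$-subalgebra $I_0\subset I$, invariant under multiplication by $\va(D)$ and $C_0(\Sigma)$ and containing $(\va-\psi)(D)$, such that $[\va,\psi]=0$ in $KK_\Sigma(D,I_0)$.
\end{proposition}

\begin{proof}
Let $P,P_\infty$ represent $b$. Extend $\beta((P-P_\infty)|_\Sigma)$ to a self-adjoint continuous section of $M_N(\A')$, add $P_\infty$ and apply the functional calculus. On an open neighbourhood $O$ of $\Sigma$, this gives a projection $\hat P$ which extends $\beta(P|_\Sigma)$. By (ii), $[\hat P]-[P_\infty]=c\cdot b'$ over $\Sigma$. As $b'$ is invertible, the same holds over $O$ after shrinking $O$. So the pair $(\hat P,P_\infty)$ has index $[\LL]$ on $Y\cap O$. The pair $(P,P_\infty)$ has the same index, because $\A$ is represented on $\HH\ot\LL$. Hence $(\hat P,P)$ has index $0$.

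By the first step, $f(\hat P-P)\in M_N(\I)$ for $f\in C_c(O)$. After shrinking $O$ again, Lemma \ref{app} provides a field of unitaries $w$ on $Y\cap O$ with
$$f(w-1)\in M_N(\I),\qquad f(wPw^*-\hat P)\in M_N(C_0(Y,\K))\qquad\forall\,f\in C_c(O).$$
Choose $I_0$ separable, with the stated invariance, and containing $(\va-\psi)(D)$ and the classes of the entries of all $f(w-1)$. Then $P$, $\hat P$ and $w$ are multipliers of $M_N(I_0)$, with $wPw^*=\hat P$ and $C_0(\Sigma)(w-1)\subset M_N(I_0)$.

The Kasparov product of $b|_\Sigma$ and $[\va,\psi]$ is $[P,\hat P]-[P_\infty,P_\infty]$, where a projection $P$ stands for the homomorphism $f\mapsto fP$ on $C_0(\Sigma)$. The cycle $(P,\hat P,1)$ is a compact perturbation of the degenerate cycle $(P,\hat P,w)$. So the product is $0$. Since $b|_\Sigma$ is invertible, $[\va,\psi]=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Take $I_0$ from Proposition \ref{step3} and $\theta,\E,w_t$ as in (\ref{stable}). Choose generators $\xi_p$ of $\E$ with $\sum\|\xi_p\|^2\le1$. Apply Proposition \ref{step2} to $\rho(a)_{pq}=\langle\xi_p,\theta(a)\xi_q\rangle$, where $\theta(1)=1$, and to a strictly positive contraction $e\in I_0$. The formula
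$$\iota(\theta(a)\xi_px)=\va(a)v_px,\qquad a\in D^+,\ x\in I_0,$$
defines a module map $\iota:\E\to I$ with
$$\iota(\xi)^*\iota(\xi')=\langle\xi,\xi'\rangle,\qquad\va(a)\iota(\xi)=\iota(\theta(a)\xi),\qquad I_0\,\iota(\E)=0.$$
So $(x,\xi)\mapsto x+\iota(\xi)$ embeds $I_0\oplus\E$ into $I$ and preserves inner products. This embedding induces a homomorphism $\iota_*:\K(I_0\oplus\E)\to I$, which is the inclusion on $I_0$ and turns multiplication by $(\va\oplus\theta)(a)$ into multiplication by $\va(a)$. The unitaries $u_t=1+\iota_*(w_t-1)$ therefore satisfy
$$u_t\va(a)u_t^*-\psi(a)=\iota_*\big(w_t(\va\oplus\theta)(a)w_t^*-(\psi\oplus\theta)(a)\big)\longrightarrow0 .$$

As $u_0=1$, this path lifts to a norm continuous path of unitaries $\hat u_t\in M$. Let $a_p,a'_p$ be the matching sections from the first step, and let $\ep_p(t)$ be the norm of $\hat u_ta_p\hat u_t^*-a'_p$ modulo $C_0(Y,\K)$. Then $\ep_p(t)\to0$. There are compact sets $Y_\nu\subset\mathrm{int}\,Y_{\nu+1}$ exhausting $Y$ such that
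$$\|(\hat u_ta_p\hat u_t^*-a'_p)(y)\|\le\ep_p(t)+1/\nu\qquad\text{for }y\notin Y_\nu,\ t\le\nu+1,\ p\le\nu.$$
Choose a continuous function $t:Y\to[0,\infty)$ which tends to infinity and is at most $\nu$ on $Y_\nu$. The unitary $y\mapsto\hat u_{t(y)}(y)$ conjugates $\va$ into $\psi$.
\end{proof}

\subsection{Transition to $C^*(G)$}

\begin{theorem}[Main result]\label{main}
Let $G$ and $G'$ be connected, simply connected two-step nilpotent Lie groups. For a homeomorphism $h:\wh G\to\wh{G'}$ the following are equivalent:
\begin{enumerate}
\item $h$ is induced by a $*$-isomorphism $C^*(G)\to C^*(G')$.
\item $h$ is induced by a Morita equivalence between $C^*(G)$ and $C^*(G')$.
\item $h$ fulfills Conditions \ref{cond}.
\end{enumerate}
\end{theorem}

\begin{proof}
In view of Proposition \ref{nec}, it remains to deduce 1 from 3. Isomorphisms $\alpha_d:A_d\to A'_d$ inducing $h|_{S_d}$ are constructed by induction. For $d=0$, compose with $h^{-1}$.

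Suppose that $\alpha_{d-1}$ is given and that $\Gamma_d\ne\emptyset$. Let $T$ be the closure of $\Gamma_d$ in $\wt T_d$, and let $\A,\A'$ be the fields over $T$ from Section \ref{Gfields}. For both fields $Y=\Gamma_d$. This is a locally compact semialgebraic set, so it has a locally finite triangulation. Since $\Sigma\subset\wt T_{d,d-1}$, the map $\alpha_{d-1}$ induces an isomorphism $\beta:\A|_\Sigma\to\A'|_\Sigma$. Hypothesis (i) of Theorem \ref{ext} follows from Condition 1 and (\ref{tauL}). Hypothesis (ii) holds with $c=\wt c\,|_T$, by Proposition \ref{class} and Condition 2. So $\beta$ extends to an isomorphism of the fields.

The kernel of $A_d\to A_{d-1}$ has spectrum $\Gamma_d$. By the Stone--Weierstrass theorem for liminal algebras \cite[11.1]{Di}, it is mapped isomorphically onto $\A|_Y$. Hence $A_d$ is the fibre product of $\A$ and $A_{d-1}$ over $\A|_\Sigma$, and likewise for $G'$. The extension of $\beta$ and $\alpha_{d-1}$ together give $\alpha_d$. For large $d$ one has $A_d=C^*(G)$.
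\end{proof}

\section{Examples: Volume forms and pencils of skew forms}\label{ex}

For the three-dimensional Heisenberg group, let $h$ fix the characters and send $\lambda$ to $t\lambda$. Then Condition 1 means $|t|=1$, and Condition 2 means $t>0$. In general, Condition 2 is usually such a sign condition.

\begin{proposition}\label{ori}
If $h$ is oriented, then $c_d(h)$ differs from the class of a line bundle by a torsion element. It is the class of a line bundle if, in addition, $\dim[\g,\g]\le4$ or the restriction of $h$ to the characters has an invertible derivative at one point.
\end{proposition}

\begin{proof}
The space $\Gamma_d$ is a vector bundle over the cone $\{\lambda:\rk\omega_\lambda=2d\}$. So it has the homotopy type of a finite complex of dimension less than $\dim\z$. Over $\Gamma_d$, the bundles $W$ and $W'$ are fibrewise homeomorphic, so they have the same Stiefel--Whitney classes and the same rational Pontryagin classes \cite{KS}. Thus $c_1(W)-c_1(W')=2x$ for an integral class $x$, and the formula for the Chern character of a Thom class gives $\mathrm{ch}\,c_d(h)=e^{\pm x}$. This proves the first claim. On a complex of dimension at most $3$, every class of rank one is that of a line bundle.

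Suppose that $h$ has an invertible derivative at $\xi_0\in\vv$. The space $\Gamma_d$ deformation retracts onto the set of orbits through the points $(\xi_0,\lambda)$. For these orbits the derivative maps $W$ onto $W'$. On a small sphere in $W$, it is linearly homotopic to $h(\xi_0+\cdot)-h(\xi_0)$ through maps without zeros. So $c_d(h)$ compares the Thom classes of two complex structures on one oriented real bundle, and these differ by a line bundle \cite{ABS}.
\end{proof}

It is left open whether the torsion element can be non-zero. In the next statement, $\omega^{\rm top}$ denotes the highest non-zero exterior power of a skew form $\omega$.

\begin{corollary}\label{vol}
Let $\Theta:\g^*\to\g'^*$ be a homeomorphism which maps each orbit onto an orbit, preserving its Liouville measure and its symplectic orientation. Assume that the restriction of $\Theta$ to the characters has an invertible derivative at one point. Then the induced map of spectra comes from an isomorphism $C^*(G)\cong C^*(G')$.

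In particular, the algebras are isomorphic if there are a linear isomorphism $B:\vv\to\vv'$ and a homeomorphism $\kappa:\z^*\to\z'^*$ with
\begin{equation}\label{top}
B^*(\omega'_{\kappa(\lambda)})^{\rm top}=\omega_\lambda^{\rm top}\qquad\forall\,\lambda\in\z^* .
\end{equation}
\end{corollary}

\begin{proof}
The map $\Theta$ carries the Euclidean measure of an orbit to $j=\hbar/\hbar'$ times that of its image. The Euclidean measure of a flat is non-zero and depends vaguely continuously on the flat. So $j$ extends to a continuous positive function on $T_d$, and the same relation holds for all flats. Disintegration gives Condition 1. For an orbit $O$, the degree of $\Theta:O_t\to\Theta(O_t)$ does not depend on $t\in[0,1]$. So the induced homeomorphism is oriented, and Proposition \ref{ori} applies.

For the last assertion take $\Theta(\xi,\lambda)=(\xi\circ B^{-1},\kappa(\lambda))$. As a multivector tangent to the orbit, $\omega_\lambda^{\rm top}$ is dual to the Liouville form, up to a constant depending only on the dimension.
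\end{proof}

Now let $\dim\z=2$ and $\dim\vv=2n$, and assume that the Pfaffian polynomial $p$, defined by $\omega_\lambda^n=p(\lambda)\,\mathrm{vol}$, is not zero. Label each real root $[\lambda]\in\mathbb P(\z^*)$ of $p$ by the pair
$$\big(\dim\ker\omega_\lambda,\ \text{multiplicity of the root mod }2\big).$$
Reading the labels around the projective line gives a possibly empty word. Regarded up to rotation and reversal, it is called the \emph{word of $G$}.

\begin{theorem}\label{pencil}
Two such groups have isomorphic $C^*$-algebras if and only if they have the same dimension and the same word.
\end{theorem}

\begin{proof}
Let $h$ fulfill Conditions \ref{cond}. By Lemma \ref{flats}, $n=n'$, and $h$ induces a homeomorphism $\kappa$ from $T_n=\z^*$ to $\z'^*$ which preserves the rank. It fixes $0$, and it maps the singular rays to the singular rays, preserving or reversing their cyclic order. The rank of $c_n(h)$ at $\lambda$ is the degree of $h|_\vv$ times the sign of $p(\lambda)p'(\kappa(\lambda))$. So $p$ and $p'$ change sign across corresponding rays, and the words agree.

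Conversely, suppose that the dimensions and the words agree. Number the singular rays $1,\dots,2r$ consecutively in both planes, with corresponding labels. For $i\le r$ let $N_i\subset\vv$ be the kernel belonging to ray $i$. The $N_i$ are eigenspaces of a regular pencil for distinct eigenvalues, so their sum is direct.

There is an isomorphism $B$ with $BN_i=N'_i$ such that $B^*(\omega'_{\lambda'})^{\rm top}$ is a positive multiple of $\omega_\lambda^{\rm top}$ whenever $\lambda,\lambda'$ lie on corresponding rays or in corresponding sectors. Indeed, as the parities agree, it suffices to arrange this on one sector and on the rays $1,\dots,r$. This prescribes the orientation behaviour of $B$ on $\vv$ and on each $N_i$, which can be achieved if $\bigoplus N_i\ne\vv$. Otherwise, since the $N_i$ are mutually orthogonal for all forms of the pencil, $\omega_\lambda=\bigoplus l_i(\lambda)\sigma_i$ with symplectic forms $\sigma_i$ on $N_i$ and linear forms $l_i$ which are positive on the first sector. The same holds for $G'$, and any $B$ with $B^*\sigma'_i=\sigma_i$ works.

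Normalize $B^*\mathrm{vol}'=\mathrm{vol}$. If $r=0$, identify $\z^*$ with $\z'^*$ and put $\kappa(\lambda)=(p(\lambda)/p'(\lambda))^{1/n}\lambda$. If $r>0$, then (\ref{top}) defines $\kappa$ on the singular rays, where it is linear. In a sector, choose an analytic arc $\lambda(u)$, $0\le u\le1$, meeting each ray once. In the corresponding sector, choose such an arc $\lambda'(u)$ from $\kappa(\lambda(0))$ to $\kappa(\lambda(1))$. The functions $p(\lambda(u))$ and $p'(\lambda'(u))$ have the same sign, vanish only at the ends, and are strictly monotone near the ends. After an increasing reparametrization of $\lambda'$, they coincide near the ends. Then
$$\kappa(t\lambda(u))=t\,\big(p(\lambda(u))/p'(\lambda'(u))\big)^{1/n}\,\lambda'(u),\qquad t\ge0,$$
extends $\kappa$ to a homeomorphism satisfying (\ref{top}), and Corollary \ref{vol} applies.
\end{proof}

So in each dimension these groups give only finitely many $C^*$-algebras, although the cross ratios of the roots of $p$ are continuous invariants of the groups.

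The orientation cannot be omitted from the invariant. Let $N$ be a nilpotent Jordan block of size $m$. The skew matrix with upper right block $\lambda_1+\lambda_2N$ and zero diagonal blocks has Pfaffian $\pm\lambda_1^m$, and its kernel at $\lambda_1=0$ is two-dimensional. Adding a second such block with $\lambda_1$ and $\lambda_2$ exchanged gives ten-dimensional groups with Pfaffians $\pm\lambda_1^2\lambda_2^2$ and $\pm\lambda_1\lambda_2^3$. If signs are ignored, the construction above yields a homeomorphism of their spectra which fulfills Condition 1. But their words differ, so their $C^*$-algebras are not even Morita equivalent.

\section{Appendix}

The notation is that of Section \ref{defs}. Let $U_c(H)$ be the group of unitaries in $1+\K(H)$, with the norm topology.

\begin{lemma}\label{app}
Let $O\supset\Sigma$ be open in $T$. Let $p,q$ be strongly continuous fields of projections on $Y\cap O$, where $p$ has infinite rank and corank and $q-p$ is norm continuous with compact values. Assume that $(q,p)$ has index $0$ in $K^0(Y\cap O)$, and that $|q(y)-p(y)|_y\to0$ as $y$ tends to any point of $\Sigma$. Then, after shrinking $O$, there is a continuous map $w:Y\cap O\to U_c(H)$ such that, as $y$ tends to any point of $\Sigma$,
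$$\|w(y)p(y)w(y)^*-q(y)\|\to0\qquad\text{and}\qquad\hbar(y)\rk(w(y)-1)\to0.$$
\end{lemma}

\begin{proof}
By \cite[10.8.7]{Di}, one may assume that $p$ is constant. The function $\ep(y)=|q(y)-p|_y+\hbar(y)$ extends continuously by $0$ to $\Sigma$, so one may assume that $\ep<1/10$. Triangulate $Y\cap O$ so finely that, on each simplex, $\ep$ and $\hbar$ vary by a factor of at most $2$ and $q$ varies by at most $\min\ep$.

At each vertex $v$, spectral truncation gives a self-adjoint $z_v$ with $\|q(v)-p-z_v\|\le\ep(v)$ and $\hbar(v)\rk z_v\le\ep(v)$. Choose a $p$-invariant subspace $E_v$ containing the range of $z_v$, such that $pE_v$ and $(1-p)E_v$ have dimension greater than $k$ and
\begin{equation}\label{Ev}
\hbar(v)\dim E_v\le(2k+4)\ep(v).
\end{equation}
Interpolate the $z_v$ linearly to a function $z$, and let $\tilde q$ be the spectral projection of $p+z$ for $(\frac12,\infty)$. Then $\|q-p-z\|\le3\ep$ and $\|\tilde q-q\|\le6\ep<1$. On a simplex $\Delta$, the operator $\tilde q-p$ is supported in $E_\Delta=\sum_{v\in\Delta}E_v$.

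The projections differing from $p$ by a compact operator form a classifying space for $K^0$. So $\tilde q$ is homotopic to the constant $p$. Therefore the principal $U_c(pH)\times U_c((1-p)H)$-bundle with fibres
$$\{w\in U_c(H):\ wpw^*=\tilde q(y)\}$$
has a section. Over $\Delta$, the elements which are the identity on $E_\Delta^\perp$ form a principal $U(pE_\Delta)\times U((1-p)E_\Delta)$-subbundle, and this contains the subbundles belonging to the faces of $\Delta$. The inclusion $U(m)\to U_c$ is $2m$-connected. By induction over the skeleta, the section can thus be deformed so that it lies in this subbundle over every $\Delta$. The resulting $w$ satisfies $wpw^*=\tilde q$, and (\ref{Ev}) shows that $\hbar\rk(w-1)$ is at most a constant multiple of $\ep$.
\end{proof}

\end{document}
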